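\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{thmcor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{citethm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\Filt}{\mathcal F}
\newcommand{\s}{\mathfrak s}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[2]{\langle #1;#2\rangle}
\DeclareMathOperator{\Sq}{Sq}
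\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}

\begin{document}
\title{Refined $s$-invariants and homotopy $4$-balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lipshitz and Sarkar refined Rasmussen's slice genus bound using stable cohomology operations on Khovanov homology, and asked whether their invariants bound the genus of surfaces in homotopy $4$-balls. We prove that they do, for every operation, in every homotopy $4$-ball that can be built without $1$-handles or without $3$-handles. In particular, they vanish on every knot that shares its $0$-surgery with a ribbon knot. The proof constructs maps of Bar-Natan complexes, compatible with Steenrod operations, for cobordisms in doubles of $2$-handlebodies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lipshitz and Sarkar used their stable homotopy refinement of Khovanov homology~\cite{LS-space} to sharpen Rasmussen's slice genus bound~\cite{Ras}. In~\cite{LS} they attach four concordance invariants $r^\alpha_\pm$, $s^\alpha_\pm$ to each stable cohomology operation $\alpha$, and they end by asking whether these invariants bound the genus of surfaces in homotopy $4$-balls. The question comes from a strategy of Freedman, Gompf, Morrison and Walker~\cite{FGMW}: if one of the invariants is nonzero on a knot that is slice in a homotopy ball, then that ball is exotic. Here we give a positive answer for all homotopy balls without $1$-handles or without $3$-handles.

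We first recall the invariants. Fix a field $\F$. The Bar-Natan complex of a knot $K$ has homology $\F^2$, and has a descending filtration $\Filt_q$ with $H^i(\Filt_q/\Filt_{q+2})=\Kh^{i,q}(K;\F)$. Let $\alpha$ be a stable operation of degree $n>0$ on cohomology with coefficients in $\F$.

\begin{definition}[{\cite[Definitions 1.1 and 1.2]{LS}}]\label{def:inv}
Consider the classes in $H^0(\Filt_q)$ whose image in $\Kh^{0,q}(K;\F)$ lies in $\alpha(\Kh^{-n,q}(K;\F))$. The odd integer $q$ is \emph{$\alpha$-half-full} if one of these classes has nonzero image in $\F^2$, and \emph{$\alpha$-full} if their images span $\F^2$. Put
\[
r^\alpha_+(K)=\max\{q\ \text{$\alpha$-half-full}\}+1,\qquad
s^\alpha_+(K)=\max\{q\ \text{$\alpha$-full}\}+3.
\]
Put $r^\alpha_-(K)=-r^\alpha_+(\overline K)$ and $s^\alpha_-(K)=-s^\alpha_+(\overline K)$, where $\overline K$ is the mirror.
\end{definition}

For $\alpha=0$ all four numbers equal Rasmussen's $s^\F$. Manifolds and surfaces will always be smooth and oriented.

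\begin{theorem}\label{thm:ball}
Let $W$ be a homotopy $4$-ball with boundary $S^3$ which has a handle decomposition without $1$-handles, or one without $3$-handles. If a knot $K$ bounds a connected, properly embedded surface of genus $g$ in $W$, then for every field $\F$ and every $\alpha$,
\[
|r^\alpha_\pm(K)|\le 2g\qquad\text{and}\qquad |s^\alpha_\pm(K)|\le 2g .
\]
\end{theorem}

This covers several standard sources of knots that are slice in a homotopy ball but are not known to be slice; see~\cite{MP,GST}.

\begin{thmcor}\label{cor:apps}
All the invariants $r^\alpha_\pm(K)$ and $s^\alpha_\pm(K)$ vanish in each of the following cases.
\begin{enumerate}
\item The $0$-surgery on $K$ is diffeomorphic to the $0$-surgery on a ribbon knot.
\item $K$ is fibered, and its closed monodromy extends over a handlebody.
\item $K$ is a component of an $n$-component link whose $0$-surgery is $\#^n(S^1\times S^2)$.
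\end{enumerate}
\end{thmcor}

The closest earlier results concern $s$ itself. Manolescu, Marengon, Sarkar and Willis~\cite{MMSW} proved an adjunction inequality for $s$ in connected sums of $\overline{\mathbb{CP}}{}^2$, and deduced the genus bound in Gluck twists. Nakamura~\cite{Nak} used their inequality to rule out the $0$-surgery examples of~\cite{MP}. See~\cite{RW,RSWWZ} for related results on skein lasagna modules, and~\cite{Man} for a survey. Ren~\cite{Ren} extended the adjunction inequality to the $s$-version of the $\Sq^1$ refinement. As he explains, it fails for the refinements in general, already for the knot $9_{42}$, so that route cannot lead to Theorem~\ref{thm:ball}. Exotic $4$-spheres have recently been announced~\cite{O}; we do not use that work. For homotopy balls that need both $1$-handles and $3$-handles, we do not settle the question of Lipshitz and Sarkar.

Theorem~\ref{thm:ball} comes from an extension of the cobordism maps. A \emph{$2$-handlebody} is a compact connected $4$-manifold $Z$ built from handles of index at most $2$. Write $DZ=Z\cup_\partial -Z$ for its double, and $DZ^{\circ\circ}$ for the cobordism from $S^3$ to $S^3$ obtained by removing two open balls from $DZ$.

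\begin{theorem}\label{thm:map}
Let $Z$ be a spin $2$-handlebody with $H_2(Z;\F)=0$. Let $\Sigma\subset DZ^{\circ\circ}$ be a connected cobordism of genus $g$ from a knot $K_0$ to a knot $K_1$, whose class in $H_2(DZ^{\circ\circ},\partial;\Z)$ is zero. Then there is a quasi-isomorphism from the Bar-Natan complex of $K_0$ to that of $K_1$, filtered of degree $-2g$, such that the induced map
\[
\Kh^{i,j}(K_0;\F)\longrightarrow \Kh^{i,j-2g}(K_1;\F)
\]
commutes up to sign with every stable cohomology operation. Each of $r^\alpha_\pm$ and $s^\alpha_\pm$ differs by at most $2g$ on $K_0$ and $K_1$.
\end{theorem}

We do not construct this map as a composition of ordinary cobordism maps, so its compatibility with cohomology operations is not formal. We prove it by realizing the image of Rozansky's projector as the image of an ordinary cobordism map, and by using the connectedness of $\Sigma$ to cancel, in pairs, the sheets that run over the dual $2$-handles.

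The hypothesis on $H_2(Z;\F)$ enters through a result on Khovanov's arc algebras $\cH_n$. Placing matchings side by side identifies $\cH_m\otimes\cH_n$ with $e\cH_{m+n}e$ for an idempotent $e$. Let $\cJ_{m,n}=\cH_{m+n}e$.

\begin{theorem}\label{thm:HH}
Over any field there are Hochschild classes $u_k\in\HH^{2k}(\cH_n)$ of quantum degree $2k+2$, for $k\ge1$ and $n\geq 0$, with the following properties.
\begin{enumerate}
\item In the derived category of bimodules, the left action of $u_k$ on $\cJ_{m,n}$ equals the right action of $u_k\otimes1+1\otimes u_k$.
\item The Koszul complex $\cK_n=\Cone(u_1)\otimes^L_{\cH_n}\dots\otimes^L_{\cH_n}\Cone(u_n)$ is a perfect complex of $\cH_n$-bimodules.
\end{enumerate}
\end{theorem}

Classes in these degrees are suggested by the conjectures in~\cite{Roz,GOR}. We construct them from the differential of Batson and Seed~\cite{BS}, and use them in the manner of the theory of support varieties~\cite{AB,EHSST}. Our comparison of parallel belts with the projector is related to one made in characteristic zero by Sullivan and Zhang~\cite{SZ}; see also~\cite{RSWWZ}. Stabilization by dotted annuli comes from Manolescu and Neithalath~\cite{MN}, and doubles play a similar role in the Floer-theoretic work~\cite{DLVW}.

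Section~\ref{sec:BN} collects what we need about Bar-Natan's complex. Theorem~\ref{thm:HH} is proved in Section~\ref{sec:HH}. Section~\ref{sec:belts} applies it to cables of Kirby diagrams. The remaining results are proved in Section~\ref{sec:main}, and Section~\ref{sec:further} lists some open questions.

\section{Bar-Natan's complex for links and tangles}\label{sec:BN}

\subsection{Cobordism maps}
Let $R=\F[h]$ and $A=R[x]/(x^2-hx)$, where multiplication by $x$ or $h$ has quantum degree $-2$. The Frobenius structure is
\[
\Delta(1)=1\otimes x+x\otimes 1-h\,1\otimes1,\quad \Delta(x)=x\otimes x,\quad \epsilon(1)=0,\quad\epsilon(x)=1 .
\]
It gives a bigraded complex $C(L)$ of free $R$-modules. Setting $h=0$ gives the Khovanov complex. The part of $C(L)$ in quantum grading $q$ is $\Filt_q$, and multiplication by $h$ is the inclusion $\Filt_{q+2}\to\Filt_q$. So a homogeneous $R$-linear chain map gives a filtered map of Bar-Natan complexes. That filtered map is a quasi-isomorphism if the original map becomes one when $h$ is inverted.

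Shade each diagram like a checkerboard, with the unbounded region white. Given an orientation $o$, \emph{label} an edge $x$ if it has black on its left, and $h-x$ otherwise. The labels are constant on Seifert circles and define the \emph{canonical generator} $\s_o\in C(L)$. A \emph{dot} at a point of the diagram is multiplication by $x$ at that point.

\begin{citethm}\label{thm:cob}
Let $S\subset[0,1]\times\mathbb R^3$ be a cobordism from $L$ to $L'$ without closed components.
\begin{enumerate}
\item\label{c1} There is a chain map $F_S\colon C(L)\to C(L')$ of bidegree $(0,\chi(S))$. Up to sign and homotopy it is an isotopy invariant of $S$ \cite{Jac,BN}.
\item\label{c2} The $\s_o$ form a basis for the homology of $h^{-1}C(L)$. We have $F_S(\s_o)=\sum_O\pm h^{k_O}\s_{O|L'}$ for some integers $k_O$, where $O$ runs over the orientations of $S$ extending $o$ \cite{Ras,MTV}.
\item\label{c3} If two points of $L\cup L'$ lie on the same component of $S$ and have the same label, then composing $F_S$ with a dot at either point gives homotopic maps. If their labels differ, the same holds with one dot replaced by $h-x$.
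\item\label{c4} At $h=0$, dots and the maps $F_S$ commute up to sign with all stable cohomology operations \cite[Theorem 4]{LS}.
\end{enumerate}
\end{citethm}

Part~(\ref{c3}) is the usual rule for moving dots. A dot commutes with elementary cobordisms supported elsewhere, and moving it across a crossing exchanges $x$ and $h-x$ up to homotopy. In part~(\ref{c4}), a dot is the composition of a saddle with the inclusion $\Kh(L)\otimes x\to\Kh(L\sqcup\bigcirc)$, and this inclusion comes from a wedge decomposition of spectra \cite[Section 3.3]{LS}.

A dot acts on $\s_o$ by $h$ or by $0$, according to the label. So the canonical generators span the joint eigenspaces of the dots, one generator for each eigenspace.

\subsection{Arc algebras and Rozansky's projector}
We identify a tangle diagram with its complex of flat (that is, crossingless) tangles and dotted cobordisms~\cite{BN}. We write $XY$ for $X$ stacked above $Y$, and $X\sqcup Y$ for $X$ beside $Y$.

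Following Khovanov~\cite{Kh}, close a tangle $X$ with $2m$ upper and $2n$ lower ends by all pairs of crossingless matchings. This gives a complex $\cM(X)$ of $(\cH_m,\cH_n)$-bimodules, projective on each side, with $\cM(1)=\cH_n$ and $\cM(XY)=\cM(X)\otimes_{\cH}\cM(Y)$. The algebra $\cH_n$ is generated by its idempotents, saddles and dots. At $h=0$ it is a finite-dimensional Frobenius algebra.

Call a flat tangle \emph{split} if no strand joins top to bottom. The functor $\cM$ identifies sums of shifted split tangles with finitely generated graded projective bimodules, and it is bijective on morphisms out of a split tangle. A projective resolution of the bimodule $\cH_n$ therefore gives a bounded-above complex $P=P_n$ of split tangles, with a map $\pi\colon P\to1$. This is Rozansky's projector~\cite{Roz}; see also~\cite{Wil}. Let $Q=\Cone(\pi)$. All our complexes of tangles have finitely many terms in each homological degree.

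\begin{lemma}\label{lem:P}
Let $X$ be a bounded-above complex of flat tangles.
\begin{enumerate}
\item\label{p1} Both $PX$ and $XP$ are projective resolutions of $\cM(X)$. Hence $PX\simeq XP$, naturally in $X$. If $X$ consists of split tangles then $QX\simeq XQ\simeq 0$. In general $QX\simeq XQ$.
\item\label{p2} Insert $\pi$ at some places in a link diagram, and invert $h$. The resulting map is injective on homology. Its image contains every canonical generator whose labels are constant across each of those places.
\end{enumerate}
\end{lemma}
\begin{proof}
The complexes $PX$ and $XP$ consist of split tangles, and $\pi$ gives quasi-isomorphisms from their bimodules to $\cM(X)$. If $X$ consists of split tangles too, these are homotopy equivalences. In general $QX\simeq QXQ\simeq XQ$. This proves~(\ref{p1}).

After inverting $h$ and splitting idempotents, a flat tangle is the direct sum of its labelings~\cite{BNM}. Two labeled tangles are isomorphic up to shift if their boundary labels agree, there are no nonzero maps between them otherwise, and their endomorphisms are scalars. Since $\Hom(S,P)\to\Hom(S,1)$ is a quasi-isomorphism for all split $S$, the map $\pi$ is equivalent to the inclusion of those summands of $1$ whose boundary labels occur on a split tangle. The constant labelings are among these.
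\end{proof}

\subsection{Sliding}
Let $T$ be an oriented tangle diagram in the complement of some disks in the plane, with an even number of alternately oriented ends on each disk. Filling the disks with matchings $\mathbf a$ gives links $T(\mathbf a)$. The sum $\cM(T)=\bigoplus_{\mathbf a}C(T(\mathbf a))$ has an action of one arc algebra for each disk.

\begin{lemma}\label{lem:slide}
Suppose that an isotopy of $\mathbb R^3$ takes $T$ to $T'$, and carries a small ball around each disk rigidly to the corresponding ball for $T'$. Then there is an isomorphism $\psi\colon H(\cM(T))\to H(\cM(T'))$ that commutes with the action at every disk whose ends are labeled $x$ in both diagrams. At $h=0$ it commutes up to sign with the saddles and dots at the other disks.
\end{lemma}
\begin{proof}
For each $\mathbf a$ the isotopy induces an isomorphism, defined up to sign. By Theorem~\ref{thm:cob}(\ref{c1}) these isomorphisms commute up to sign with saddles inside the disks. Dots are governed by Theorem~\ref{thm:cob}(\ref{c3}). As in~\cite{Sano}, fix each sign so that $\s_o$ goes to $+h^k\s_o$ for some $k$. A saddle between two arcs labeled $x$ also sends $\s_o$ to $+h^k\s_o$, because $x^2=hx$ and $\Delta(x)=x\otimes x$. So $\psi$ commutes with such saddles exactly.
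\end{proof}

In our applications each $T(\mathbf a)$ is an unlink. The homology then lies in degree $0$, and determines the complex in the derived category.

Let $\cE=\cE_n$ be the tangle made of $2n$ vertical strands and one circle, the \emph{belt}, around all of them. The two belts of $\cE^2$ bound a narrow annulus. We draw it black and orient the belts as its boundary. Creating and capping this annulus gives maps $\nu\colon1\to\cE^2$ and $\nu^*\colon\cE^2\to1$. Let $x,x'$ be dots on the two belts, placed to the left of the strands.

\begin{corollary}\label{cor:belt}
There is an equivalence $P\cE^2\simeq P\otimes A\otimes A$ under which $x,x'$ act on the two factors $A$ and, for suitable choices of sign, $\nu$ and $\nu^*$ become $\Delta(1)$ and $a\otimes b\mapsto\epsilon(ab)$. Hence $P\cE^{2N}\simeq P\otimes A^{\otimes 2N}$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:slide} to the isotopy that slides the annulus off the lower matching, and then apply Lemma~\ref{lem:P}(\ref{p1}). By isotopy invariance, $\nu$ and $\nu^*$ have the stated form up to a sign for each pair of matchings. They are bimodule maps, and any two matchings are related by saddles, which do not kill $\s_o$. So the sign is constant.
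\end{proof}

\section{Additive classes in Hochschild cohomology}\label{sec:HH}

In this section $h=0$, so $A=\F[x]/(x^2)$.

\subsection{Construction}
Close $2n$ vertical strands by an upper and a lower matching. Add a circle, the \emph{probe}, which crosses over all the strands from left to right and returns along an arc passing below the lower matching. Number the crossings $1,\dots,2n$ from the left. Let $N=N_n$ be the Khovanov chain group of this diagram, summed over all pairs of matchings. It is an $\cH_n$-bimodule, and $A$ acts on it by a dot $x$ on the returning arc.

Index the resolutions by monomials in exterior variables $\theta_1,\dots,\theta_{2n}$. For $v$ in a resolution with $p$ one-smoothings, put $|v|=p-n$. Let $s_c$ be the saddle at crossing $c$, in either direction. Following~\cite{BS}, define
\[
d=\sum_c\theta_c\,s_c,\qquad d^*=\sum_c(-1)^c\frac{\partial}{\partial\theta_c}\,s_c .
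\]
The operator $s_c^2$ is the sum of the dots on the two edges of the probe at $c$. Hence $dd^*+d^*d=\sum_c(-1)^cs_c^2$ telescopes to zero.

The complex $(N,d)$ is the Khovanov complex of our diagram. The complex $(N,d^*)$, graded by $-|v|$, is the Khovanov complex with the probe underneath. All these links are unlinks, so the homologies $E^+=H(N,d)$ and $E^-=H(N,d^*)$ lie in degree $0$. Lifting the probe off and applying Lemma~\ref{lem:slide} gives
\begin{equation}\label{eq:E}
E^+\cong E\otimes A ,
\end{equation}
where $E$ is $\cH_n$ with its right action twisted by an automorphism $\tau$ that multiplies saddles and dots by signs. The twist arises because the shading is reversed inside the probe.

Let $y$ have bidegree $(2,2)$, and form the complexes
\[
N^+=(N[y],\,d+yd^*),\qquad N^-=(N[y],\,d^*+yd),
\]
where $v$ has homological degree $\pm|v|$ in $N^\pm$. Filtering by powers of $y$ shows that $H(N^\pm)=E^\pm[y]$. Truncation in degree $0$ thus gives canonical morphisms $E^\pm\to N^\pm$ in the derived category of $A$-linear bimodules, and hence isomorphisms $E^\pm[y]\cong N^\pm$.

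The formula $\Psi(v)=y^{|v|}v$ defines a bigraded isomorphism from $N^+[y^{-1}]$ to $N^-[y^{-1}]$, and $y^n\Psi$ is polynomial. So $\Psi$ corresponds to a sum
\[
\sum_{k=0}^nc_ky^{-k},\qquad c_k\in\Ext^{2k}(E^+,E^-).
\]
Only $c_0$ acts nontrivially on homology, so $c_0$ is an isomorphism. By~\eqref{eq:E}, the left action identifies the $A$-linear group $\Ext(E^+,E^+)$ with $\HH^*(\cH_n)\otimes A$. We may therefore write
\[
c(N)=c_0^{-1}\sum_kc_ky^{-k}=\sum_k(a_k+xb_k)y^{-k}=a+xb ,
\]
with $a_k,b_k\in\HH^{2k}(\cH_n)$, $a_0=1$ and $b_0=0$.

\begin{definition}
The classes $u_k$ are given by $b/a=\sum_{k\ge1}u_ky^{-k}$.
\end{definition}

Since $x$ has quantum degree $-2$, the class $u_k$ has bidegree $(2k,2k+2)$.

The construction of $c(N)$ uses only the two differentials and the fact that both homologies lie in degree $0$. It is natural for maps that commute with $d$ and $d^*$, and it is multiplicative under tensor products. It is also compatible with tensoring by a bimodule on the left. Indeed, $N^\pm$ are bounded-below complexes of left projectives with left projective homology, so they split as complexes of left modules over the Frobenius algebra $\cH_n$.

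\subsection{Additivity}

\begin{proof}[Proof of Theorem~\ref{thm:HH}(1)]
Place two lower matchings side by side, each with its own probe. A saddle between the two returning arcs gives a map
\[
\mu\colon\cJ_{m,n}\otimes(N_m\otimes N_n)\longrightarrow N_{m+n}\otimes\cJ_{m,n}.
\]
It commutes with $d$ and $d^*$, and takes both dots $x',x''$ to the dot $x$. On $d$-homology it merges two split unknots. So it is surjective there, with kernel the image of $x'-x''$. After undoing the twist $\tau\otimes\tau$, it is therefore the multiplication map
\[
\cJ_{m,n}\otimes A\otimes A\to\cJ_{m,n}\otimes A .
\]
Restrict the identity $c(N_{m+n})\mu=\mu\,(c(N_m)\otimes c(N_n))$ to $\cJ_{m,n}\otimes1\otimes1$. We get
\[
a+xb=(a'+xb')(a''+xb'')
\]
in $\Ext(\cJ_{m,n},\cJ_{m,n})\otimes A[y^{-1}]$. Here $a,b$ act through $\cH_{m+n}$, and the primed series act through $\cH_m$ and $\cH_n$. Even Hochschild classes commute with all morphisms, so $b/a=b'/a'+b''/a''$.
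\end{proof}

For $1\le i<2n$, let $\cup_i$ be the flat tangle with $2n-2$ through-strands and one arc joining the upper ends $i$ and $i+1$.

\begin{lemma}\label{lem:cup}
The left and right actions of $u_k$ on $\cM(\cup_i)$ agree.
\end{lemma}
\begin{proof}
Pushing the arc under the probe is a Reidemeister~II move. Let $\theta,\theta'$ be the variables of the two new crossings, ordered last, and named so that the resolution $\theta$ is the old diagram. The resolution $\theta'$ has a new circle. Bar-Natan's homotopy equivalence for $d$ \cite{BN} is
\[
f\colon\cM(\cup_i)\otimes N_{n-1}\to N_n\otimes\cM(\cup_i),\qquad f(v)=v\theta+(\iota sv)\theta',
\]
where $s$ is the saddle between the arc and the probe, and $\iota$ is the birth of the circle.

The part of $d^*$ coming from the new crossings sends the two terms of $f(v)$ to $\pm sv$. The signs are opposite because the crossings are consecutive. So $f$ also commutes with $d^*$, and naturality of $c$ gives the lemma.
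\end{proof}

\subsection{Finiteness}
Let $\cI$ be the thick subcategory of the bounded derived category of $\cH_n$-bimodules generated by the bimodules $\cM(\cup_i)\otimes_{\cH_{n-1}}X$, with $X$ projective as a right $\cH_n$-module. It is preserved by twisting with $\tau$.

\begin{lemma}\label{lem:top}
For $n\geq1$, the cone of $b_n$ lies in $\cI$.
\end{lemma}
\begin{proof}
Reduce $y^n\Psi$ modulo $y$. This shows that $c_n$ is represented by the map $(N,d)\to(N,d^*)$ which is the identity on the all-zero resolution $N^{\mathbf 0}$ and vanishes on the other resolutions.

At one of the crossings $1$ and $2n$, the zero-smoothing joins the returning arc to the lower end of a vertical strand. Let $N^0$ be the span of the resolutions with a zero-smoothing at this crossing. Then $c_n$ factors as
\begin{equation}\label{eq:factor}
(N,d)\to(N^0,d)\to N^{\mathbf 0}\to(N^0,d^*)\to(N,d^*).
\end{equation}
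Take a resolution in $N^0$ other than $N^{\mathbf 0}$, and read it starting from the chosen crossing. The first change from a zero-smoothing to a one-smoothing produces an arc joining two adjacent upper ends. So this resolution lies in $\cI$. Hence the two middle maps in~\eqref{eq:factor} have cones in $\cI$.

Smoothing the chosen crossing gives an unlink with one component fewer. The homologies of $N^0$ therefore lie in one degree and have half the dimension of $E^\pm$. By the skein exact sequences, $E^+\to H(N^0,d)$ is surjective and $H(N^0,d^*)\to E^-$ is injective. On $N^0$, the dot $x$ equals the right action of a central element $z\in\cH_n$, namely the dot on that lower end.

Identify both $E^+$ and $E^-$ with $E\oplus Ex$, using $c_0$. The image of $Ex$ in $H(N^0,d)$ is the image of $Ez$. So $E\to H(N^0,d)$ is surjective, and hence an isomorphism. An element $e_0+e_1x$ in the image of $H(N^0,d^*)$ satisfies $e_0=e_1z$. So the coefficient of $x$ defines an injection $H(N^0,d^*)\to E$, which is again an isomorphism.

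Now $b_n$ is the component of $c_n$ from $E$ to $Ex$. Up to the two isomorphisms just found, it is the composition of the two middle maps in~\eqref{eq:factor}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HH}(2)]
We use induction, starting from $\cH_0=\F$. Let $\cK'$ be the Koszul complex of $\cH_n$ on $u_1,\dots,u_{n-1}$. By Lemma~\ref{lem:cup},
\[
\cK'\otimes^L\cM(\cup_i)\otimes X\cong\cM(\cup_i)\otimes\cK_{n-1}\otimes^L X .
\]
This is perfect when $X$ is right projective. By Lemma~\ref{lem:top}, $\cK'\otimes^L\Cone(b_n)$ is perfect. In other words, $b_n$ acts invertibly on $\cK'$ in the quotient by the perfect complexes.

We have $u_n=b_n-\sum_{k<n}a_{n-k}u_k$, and each $u_k$ with $k<n$ acts nilpotently on $\cK'$. So $u_n$ also acts invertibly in that quotient. Thus $\cK_n$ is perfect.
\end{proof}

\begin{corollary}\label{cor:fg}
Let $\Lambda=\bigotimes_j(\cH_{r_j}\otimes\cH_{r_j}^{\mathrm{op}})$. Let $T$ be a cohomological functor, of either variance, from $D^b(\Lambda)$ to graded vector spaces. Suppose that all values of $T$ are bounded below, and that its values on perfect complexes are finite-dimensional. Then $T(\bigotimes_j\cH_{r_j})$ is finitely generated over the polynomial ring on the classes $u_1,\dots,u_{r_j}$ of all the factors.
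\end{corollary}
\begin{proof}
For each of these classes $u$, the module $T(X)/uT(X)$ embeds in a shift of $T(\Cone(u|_X))$. If the latter is finitely generated then so is $T(X)$, by the graded Nakayama lemma. Start from the perfect complex $\bigotimes_j\cK_{r_j}$ and remove one cone at a time.
\end{proof}

\section{Belts and cables}\label{sec:belts}

\subsection{Many parallel belts}
Fix $\eps>0$ with $4n\eps\le1$ for all the numbers $2n$ of strands under consideration. To the bidegree $(i,j)$ assign the weight
\[
\delta=j-(1+\eps)i .
\]
Say that a complex has \emph{size at most $c$} if, at $h=0$, it is homotopy equivalent to a bounded-above complex of shifted flat tangles without circles in which every shift has $\delta\le c$. When complexes are glued in a fixed planar diagram, their sizes add, up to a constant that accounts for the new circles.

\begin{lemma}\label{lem:size}
The projector $P$ has finite size. There is a constant $C$, independent of $N$, such that $Q\cE^N$ has size at most $(1-\eps)N+C$, and both $P\cE^{2N}$ and $\cE^{2N}$ have size at most $2N+C$.
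\end{lemma}
\begin{proof}
Let $S$ be the sum of the simple bimodules. The terms of the minimal resolution of $\cH_n$ correspond to a basis of $\Ext(\cH_n,S)$, with opposite bidegrees. By Corollary~\ref{cor:fg} this group is finitely generated over $\F[u_1,\dots,u_n]$, and $\delta(u_k)=2-2k\eps\geq0$. So $P$ has finite size.

Next we simplify one belt around $k=2n$ strands. It has two rows of $k$ crossings. If a resolution has $k$ through-strands, then its upper row is a single cap on $k+2$ points and its lower row is a single cup. Number their positions $p,p'\in\{0,\dots,k\}$ so that the resolution has $p+p'$ one-smoothings. Its shift is $(i,i)$, where $i=p+p'-k$. It is the identity tangle if $|p-p'|=1$, and the identity together with a circle if $p=p'$. Otherwise it has fewer through-strands.

Replace each circle by two summands, with quantum shifts $\pm1$. For $p<k$, the summand of $(p,p)$ with shift $+1$ maps isomorphically to $(p+1,p)$ by a merge. These pairs lie in disjoint homological degrees, so we can cancel them all by Gaussian elimination. The remaining copies of the identity have $\delta=1-k\eps$ or $\delta\le k\eps$. In both cases $\delta\le1-\eps$. Every other term has the form $\cup_iT$.

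Lemma~\ref{lem:P}(\ref{p1}) and Reidemeister~II moves give
\[
Q_n\cE_n^N\cup_iT\simeq\cup_i\,Q_{n-1}\cE_{n-1}^N\,T .
\]
So the complexes $Q_n\cE_n^N$ have size bounds $\beta_n(N)$ satisfying
\[
\beta_n(N+1)\le\max\{\beta_n(N)+1-\eps,\ \beta_{n-1}(N)+C'\}
\]
for a constant $C'$. Since $Q_0\simeq0$ and $\beta_n(0)$ is finite, induction gives the bound for $Q\cE^N$. The bound for $P\cE^{2N}$ follows from Corollary~\ref{cor:belt}. The triangle $P\to1\to Q$ then gives the bound for $\cE^{2N}$.
\end{proof}

\begin{corollary}\label{cor:range}
Consider a link diagram with boxes. Suppose that $d$ boxes are distinguished, and that the others are filled with fixed complexes of finite size. Insert $\pi\colon P\cE^{2N}\to\cE^{2N}$ in each distinguished box. For any $B$ and all large $N$, the resulting map is an isomorphism on $H^{i,j}$ whenever $|i|\le B$ and $j\ge2dN-B$. This holds both at $h=0$ and over $R$.
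\end{corollary}
\begin{proof}
Apply $\pi$ in one box at a time. By Lemma~\ref{lem:size}, at $h=0$ the homology of each cone lies in $\delta\le2dN-2\eps N+C$. This proves the claim at $h=0$. Over $R$, in each homological degree, the part in quantum grading $j$ has a finite filtration whose quotients are the $h=0$ parts in gradings at least $j$.
\end{proof}

\begin{corollary}\label{cor:invariant}
Let $L_P$ be the complex obtained by inserting $P$ in some boxes of a diagram of a link $L$. At $h=0$, the image of $\pi\colon H(L_P)\to\Kh(L)$ is preserved by all stable cohomology operations.
\end{corollary}
\begin{proof}
Suppose there are $d$ boxes. Let $L_N$ be $L$ with $2N$ belts added at each box. Capping the belts in pairs by the dotted annuli $\nu^*x$ gives a map
\[
c_N\colon\Kh^{i,j+2dN}(L_N)\to\Kh^{i,j}(L).
\]
This map commutes with $\pi$, and by Corollary~\ref{cor:belt} it is surjective once the projectors are inserted. For fixed $(i,j)$ and large $N$, Corollary~\ref{cor:range} shows that $\pi$ is onto the source of $c_N$. Hence $c_N$ and $\pi$ have the same image in $\Kh^{i,j}(L)$.

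Choose $N$ large enough for both the source and the target of a given operation, and apply Theorem~\ref{thm:cob}(\ref{c4}) to $c_N$.
\end{proof}

\subsection{Cables of Kirby diagrams}\label{sub:cables}
Fix a Kirby diagram with dotted circles $a_1,\dots,a_d$ and oriented, blackboard-framed attaching circles $\gamma_1,\dots,\gamma_l$. Draw each $a_i$ as a belt around a bundle of vertical strands. Let $\ell_{ij}$ be the linking number of $a_i$ and $\gamma_j$. Let $m_j$ be a meridian of $\gamma_j$, placed where $\gamma_j$ runs upward.

Given integers $r_j\ge0$, replace $\gamma_j$ by $2r_j$ parallel copies. Orient them as the boundary of $r_j$ parallel black strips, and call the resulting link $\Gamma$. Mark a box across $\Gamma$ at each $a_i$ and each $m_j$. All labels at these boxes are $x$.

Write $\br XY$ for the complex obtained by inserting complexes $X_i$ in the boxes $a_i$ and $Y_j$ in the boxes $m_j$. We use a single symbol when all the $X_i$, or all the $Y_j$, are of the same kind. For example,
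\[
\br{\cE^{2N}}{\cE^{2n}}=C(J_{N,n}),
\]
where $J_{N,n}$ is the union of $\Gamma$, $2N$ copies of each $a_i$, and $2n$ copies of each $m_j$.

At $h=0$ the class $u_k$ lifts to a chain map $P\to P$. We write $u_k(a_i)$ and $u_k(m_j)$ for this map in the corresponding box.

\begin{prop}\label{prop:flux}
At $h=0$ we have $u_k(a_i)=\sum_j\ell_{ij}u_k(m_j)$ on $H\br PP$.
\end{prop}
\begin{proof}
We use three local facts, each of which holds up to homotopy.
\begin{enumerate}
\item[(a)] On $PP\simeq P$, the two copies of $u_k$ agree. This holds for any Hochschild class.
\item[(b)] Let $X=P\sqcup\dots\sqcup P$. On $PX\simeq X$, the map $u_k$ of the wide projector is the sum of the maps $u_k$ of the narrow ones. For two factors $\cM(X)=\cJ_{m,n}\otimes^L e\cH_{m+n}$, so this is Theorem~\ref{thm:HH}(1). The general case follows by iteration.
\item[(c)] Rotating $P$ through a half turn in the plane gives another resolution of the identity, and carries $u_k$ to $-u_k$. To see this, close the top of $P(P\sqcup P)$ with the nested matching $\cap$. The complex $\cap P\simeq\cap$ has no self-maps of positive homological degree. So by~(b) the two narrow copies of $u_k$ sum to zero. Now compare with~(a).
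\end{enumerate}

Insert an extra copy of $P_{r_j}$ just before and just after each passage of the cable of $\gamma_j$ through a box $a_i$. Turn each copy to follow the direction of $\gamma_j$. We claim that applying $\pi$ to the extra copies is a quasi-isomorphism onto $\br PP$.

Remove the copies one at a time, in reverse order along $\gamma_j$ from $m_j$. Each cone has $Q$ at one place on the cable and $P$ at the preceding place. If a box $a_i$ lies between these places, move $P$ past it by Lemma~\ref{lem:P}(\ref{p1}) and use $QP\simeq0$. Otherwise the two places are joined by an arc of the cable. For each term of $P$, slide its matching along that arc by Reidemeister moves until it meets $Q$, where it gives a contractible complex. The cone is bounded above, so it is acyclic. This proves the claim.

Now consider the part $T$ of the diagram made of the cabled arcs that join consecutive narrow projectors outside the boxes $a_i$. Each end of an arc lies on a disk, which holds one of the two matchings of a term of $P$. Shrinking each arc along itself is an isotopy from $T$ to a disjoint union of straight cables. By Lemma~\ref{lem:slide}, $\cM(T)$ is quasi-isomorphic to a tensor product of regular bimodules $\cH_{r_j}$, one for each arc.

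So the maps $u_k$ at the two ends of an arc agree on homology. By Lemma~\ref{lem:P}(\ref{p1}) and~(a), they also agree across a box $a_i$. Hence all the narrow projectors on $\gamma_j$ give the same operator $u_k(m_j)$. By~(b) and~(c), $u_k(a_i)$ is the sum of these operators over the passages through $a_i$, with sign $+$ for upward passages and sign $-$ for downward ones.
\end{proof}

\subsection{A vanishing theorem}
Put
\[
V_n'=\br P{P\cE^{2n}},\qquad V_n=\br P{\cE^{2n}},\qquad W_n=\Cone(\pi\colon V'_n\to V_n).
\]
Creating a dotted annulus $x\nu$ in every box $m_j$ gives maps $\sigma$ from level $n$ to level $n+1$, of bidegree $(0,-2l)$.

\begin{prop}\label{prop:vanish}
Suppose that the matrix $(\ell_{ij})$ has rank $l$ over $\F$. Then at $h=0$ we have $\varinjlim_nH(W_n)=0$.
\end{prop}
\begin{proof}
Let $\Lambda$ be as in Corollary~\ref{cor:fg}, and let $D=\bigotimes_j\cH_{r_j}$. Let $1\to P^\vee$ be the dual of $\pi$. It is an injective resolution of the regular bimodule by split tangles. By Theorem~\ref{thm:HH}(2), we can represent the Koszul complex $\cK$ in each box $a_i$ by a bounded complex of split tangles.

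\emph{Step 1: $H\br\cK P$ is finite-dimensional.} The operator $u_k(a_i)-\sum_j\ell_{ij}u_k(m_j)$ is natural in the bimodules resolved in the boxes $a_1,\dots,a_d$. By Proposition~\ref{prop:flux} it vanishes for the regular bimodules. Nilpotence of a natural operator passes to cones, so this operator is nilpotent on $H\br\cK P$.

Each $u_k(a_i)$ is also nilpotent there, since $\cK$ is bounded. All these operators commute, so the rank hypothesis makes every $u_k(m_j)$ nilpotent. By Corollary~\ref{cor:fg}, the graded dual of $H\br\cK P$ is finitely generated over these nilpotent operators. It is therefore finite-dimensional.

\emph{Step 2: $\br\cK P\to\br\cK{P^\vee}$ is a quasi-isomorphism.} For $Y\in D^b(\Lambda)$, choose a projective resolution $P(Y)$ and an injective resolution $I(Y)$. Since $\Lambda$ is self-injective, both consist of split tangles. Put
\[
T(Y)=H\bigl(\Cone(\br\cK{P(Y)}\to\br\cK{I(Y)})\bigr).
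\]
This Tate homology is a cohomological functor that vanishes on perfect complexes. By Step~1, $T(D)$ is bounded below.

Suppose that $T(Y)$ is nonzero and bounded below, and let $u$ be a self-map of $Y$ of positive degree. A class of lowest degree is not in the image of $u$. So $T(\Cone(u))$ is also nonzero and bounded below. Finitely many such cones lead from $D$ to the perfect complex $\bigotimes_j\cK_{r_j}$. Hence $T(D)=0$.

\emph{Step 3: the proposition holds with $\cK$ in the boxes $a_i$.} Consider the maps
\[
\br\cK{P\cE^{2n}}\longrightarrow\br\cK{\cE^{2n}}\longrightarrow\br\cK{P^\vee\cE^{2n}} .
\]
By Corollary~\ref{cor:belt}, $\cM(\cE^{2n})$ is quasi-isomorphic to a sum of regular bimodules. So Step~2 shows that the composition is a quasi-isomorphism.

The mirror of a belt is isotopic to a belt. Dualizing Lemma~\ref{lem:size}, we see that the cone of the second map has its homology in $\delta\ge-2ln+2\eps n-C$. Since $\sigma$ lowers $\delta$ by $2l$, each class in this cone is killed by a power of $\sigma$. So the second map is an isomorphism in the limit, and hence so is the first.

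\emph{Step 4: replacing $\cK$ by $P$.} For a tuple $X$ of bounded complexes of bimodules, let $T'(X)$ be the limit in the proposition, formed with projective resolutions of $X$ in the boxes $a_i$. At each level $n$ the cone is bounded above. So every $u=u_k(a_i)$ is locally nilpotent on $T'(X)$.

If $T'(\Cone(u|_X))=0$, then $u$ is also bijective on $T'(X)$, and so $T'(X)=0$. Start from Step~3 and remove the cones in $\cK$ one at a time.
\end{proof}

\begin{corollary}\label{cor:vanish}
Under the same hypothesis:
\begin{enumerate}
\item\label{v1} At $h=0$, the map $\pi\colon H(V_n')\to H(V_n)$ is injective for every $n$.
\item\label{v2} Let $C$ be a bounded complex of finitely generated free graded $R$-modules. For every $n_0$ there is an $n\geq n_0$ such that $\sigma^{n-n_0}$ kills the $h$-torsion of $H^0(W_{n_0}\otimes_RC)$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Corollary~\ref{cor:belt}, $\sigma$ is injective on $H(V'_n)$. Since $\pi$ is injective in the limit, we get~(\ref{v1}).

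For~(\ref{v2}), the proposition and the long exact sequence for multiplication by $h$ show that $h$ is bijective on $\varinjlim H(W_n\otimes C)$. So every torsion class dies at some level. The torsion submodule is finitely generated, so one level works for all of it.
\end{proof}

\section{Cobordisms in doubles}\label{sec:main}

Fix $Z$ and $\Sigma$ as in Theorem~\ref{thm:map}.

\subsection{Reduction to an ordinary cobordism}

\begin{lemma}\label{lem:topology}
There are a Kirby diagram and a cable $\Gamma$ as in Section~\ref{sub:cables}, an integer $n_0$, and a connected cobordism $\Sigma_0\subset[0,1]\times\mathbb R^3$ from $K_0$ to the split union $J_{0,n_0}\sqcup K_1$, such that:
\begin{enumerate}
\item the matrix $(\ell_{ij})$ has rank $l$ over $\F$, and $\Gamma$ is an unlink;
\item the circles $a_i$ bound disjoint disks in the complement of $\Sigma_0$;
\item $\chi(\Sigma_0)=-2g-2\sum_jr_j-2ln_0$.
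\end{enumerate}
\end{lemma}
\begin{proof}
Identify the $1$-skeleton of $Z$ with the complement in $B^4$ of standard disks bounded by dotted circles $a_i$. By twisting $1$-handles, arrange that its spin structure is the one induced from $B^4$. All framings are then even. The rank condition is the hypothesis $H_2(Z;\F)=0$.

The double is obtained by attaching $2$-handles along the $0$-framed meridians $m_j$, followed by $3$-handles and a $4$-handle \cite[Example 4.6.3]{GS}. Let $Z'$ be its $2$-skeleton. Sliding over the $m_j$ changes crossings among the $\gamma_j$, and changes framings by $2$, without changing $(\ell_{ij})$. So we may assume that the $\gamma_j$ form a $0$-framed unlink when the other circles are erased. Every cable $\Gamma$ is then an unlink.

By general position, $\Sigma$ and the two removed balls lie in $Z'$. The class of $\Sigma$ in $H_2(Z')$ is a combination of attaching spheres of $3$-handles. Tube $\Sigma$ to suitably oriented, pushed-in copies of these spheres. This makes its class zero and does not change its genus.

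Move the balls into the $0$-handle, and arrange that $\Sigma$ meets each $2$-handle in parallel copies of its core. Each handle contains equally many copies of each orientation. After an isotopy they alternate as in Section~\ref{sub:cables}, and each handle $m_j$ contains the same number $2n_0$ of them.

Delete these cores. The remaining surface is connected, lies in $B^4$ minus two balls, and misses the disks bounded by the $a_i$. Finally, drill out an arc from the ball for $K_1$ to $\partial B^4$, avoiding all the surfaces. This gives a cobordism in $[0,1]\times S^3$, which we may assume lies in $[0,1]\times\mathbb R^3$.
\end{proof}

\subsection{Construction of the map}
Write
\[
U_n=\br{\cE^{2N}}{\cE^{2n}}\otimes C(K_1),\qquad U_n'=\br{\cE^{2N}}{P\cE^{2n}}\otimes C(K_1),
\]
so that $U_n=C(J_{N,n}\sqcup K_1)$. The integers $n$ and $N$ will be chosen below. We use three kinds of ordinary dotted cobordism maps.
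\begin{itemize}
\item Add to $\Sigma_0$ exactly $2N$ parallel copies of the disk bounded by each $a_i$, and compose with $\sigma^{n-n_0}$. This gives $w_n\colon C(K_0)\to U_n$.
\item For a subset $S$ of the $ln$ pairs of meridians, let $\iota_S\colon U_0\to U_n$ create each pair by an annulus, with a dot if the pair is in $S$. The same formula defines $\iota_S\colon U'_0\to U'_n$.
\item Let $G\colon U_0\to C(K_1)$ cap the copies of the $a_i$ in pairs by dotted annuli, and then cap the unlink $\Gamma$ by disks.
\end{itemize}

By Corollary~\ref{cor:belt}, $U_n'\simeq U'_0\otimes A^{\otimes2ln}$. Applying $\epsilon$ to each factor $A$ defines $\kappa\colon U'_n\to U'_0$. If $S_*$ is the set of all the pairs, then
\begin{equation}\label{eq:kappa}
\kappa\iota_{S_*}\simeq1,\qquad\kappa\iota_S\simeq0\quad\text{for }S\ne S_* .
\end{equation}
We do not claim that $\kappa$ is compatible with cohomology operations.

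\begin{lemma}\label{lem:lift}
There is an $n\geq n_0$ such that, for all large $N$, we have $w_n\simeq\pi\tilde w$ for a homogeneous chain map $\tilde w\colon C(K_0)\to U'_n$.
\end{lemma}
\begin{proof}
Let $C=\Hom_R(C(K_0),C(K_1))$, and choose $n$ by Corollary~\ref{cor:vanish}(\ref{v2}). This choice does not depend on $N$.

The map $w_{n_0}$ is a class in $H^0(\br{\cE^{2N}}{\cE^{2n_0}}\otimes C)$ of quantum degree $2dN+\chi(\Sigma_0)$. For large $N$, Corollary~\ref{cor:range} lifts it to a class $w'$ in
\[
H^0(\br{P\cE^{2N}}{\cE^{2n_0}}\otimes C)\cong H^0(V_{n_0}\otimes C)\otimes A^{\otimes2dN}.
\]
The obstruction to lifting $w'$ from $V_{n_0}$ to $V'_{n_0}$ lies in $H^0(W_{n_0}\otimes C)\otimes A^{\otimes2dN}$. We claim that it is $h$-torsion.

After inverting $h$, homogeneous chain maps are determined up to homotopy by their effect on homology. Since $\Sigma_0$ is connected, $w_{n_0}$ takes each canonical generator of $K_0$ to a combination of canonical generators in which $\Gamma$ has its given orientation or the reverse one. These generators have constant labels across all the boxes. By Lemma~\ref{lem:P}(\ref{p2}) they lift, uniquely, when projectors are inserted in any of the boxes. This proves the claim.

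By the choice of $n$, the class $\sigma^{n-n_0}w'$ lifts to $\br{P\cE^{2N}}{P\cE^{2n}}\otimes C$. Applying $\pi$ in the boxes $a_i$ gives $\tilde w$.
\end{proof}

Fix this $n$. By Corollary~\ref{cor:range}, applied to the boxes $a_i$, and by Corollary~\ref{cor:vanish}(\ref{v1}), for any $B$ we can take $N$ so large that
\begin{equation}\label{eq:inj}
\pi\colon H^{i,j}(U'_n/h)\to H^{i,j}(U_n/h)\text{ is injective if }|i|\le B,\ j\ge2dN-B.
\end{equation}
The map $w_n$ has quantum degree $2dN-2g-2\sum r_j-2ln$. Choose $B$ so that this range includes all homological gradings of $\Kh(K_0)$ and $\Kh(K_1)$, and all quantum gradings of $\Kh(K_0)$ shifted by the degree of $w_n$. This choice does not depend on $N$. Now fix a large $N$ and define
\[
F=G\,\pi\,\kappa\,\tilde w\colon C(K_0)\longrightarrow C(K_1).
\]
The maps $\kappa$ and $G$ have quantum degrees $2ln$ and $2\sum r_j-2dN$. So $F$ has bidegree $(0,-2g)$.

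\begin{lemma}\label{lem:Lee}
After inverting $h$, the map $F$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Let $o$ be an orientation of $K_0$. It determines orientations of $\Sigma_0$ and $K_1$, and the dots determine the orientations of the added annuli. So $w_n(\s_o)$ is a sum, with unit coefficients, of canonical generators $\mathfrak t_O$, one for each orientation $O$ of the copies of the $a_i$.

By Lemma~\ref{lem:P}(\ref{p2}), $\mathfrak t_O$ has a unique preimage under $\pi$. This preimage is a joint eigenvector of the dots. So it has the form $\eta\otimes v$, where $v\in A^{\otimes 2ln}$ is a tensor product of factors $x$ and $h-x$. The map $\kappa$ sends it to $\pm\eta$.

The class $\pi\eta$ is a nonzero homogeneous joint eigenvector of the remaining dots, with the same eigenvalues as $\mathfrak t_O$. It is therefore a unit times the canonical generator of $J_{N,0}\sqcup K_1$ for the restricted orientation. By Theorem~\ref{thm:cob}(\ref{c2}), $G$ kills this generator for all but one $O$. For that $O$, it gives a unit times the canonical generator of $K_1$ determined by $o$.
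\end{proof}

\subsection{Cohomology operations}

\begin{prop}\label{prop:commute}
At $h=0$, the map $F$ commutes up to sign with every stable cohomology operation $\alpha$.
\end{prop}
\begin{proof}
We work on homology at $h=0$. Let $\xi\in\Kh(K_0)$ be homogeneous. We may assume that the homological grading of $\alpha\xi$ occurs in $\Kh(K_1)$, since otherwise $F\alpha\xi$ and $\alpha F\xi$ both vanish. Then~\eqref{eq:inj} applies in the bidegrees of both $w_n\xi$ and $w_n\alpha\xi$.

The two meridians in each pair lie on one component of the cobordism that defines $w_n$. That component is either $\Sigma_0$ or an added annulus. By Theorem~\ref{thm:cob}(\ref{c3}), the difference $x-x'$ of their dots kills $w_n\xi$. By~\eqref{eq:inj} it also kills $\tilde w\xi$.

The kernel of $x-x'$ on $A\otimes A$ is spanned by $\Delta(1)$ and $x\Delta(1)$. By Corollary~\ref{cor:belt} and~\eqref{eq:kappa}, there are therefore classes $\eta_S\in H(U'_0/h)$ with
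\[
\tilde w\xi=\sum_S\iota_S\eta_S,\qquad F\xi=G\pi\eta_{S_*}.
\]
The classes $\pi\eta_S$ lie in the Khovanov homology of the link $J_{N,0}\sqcup K_1$, so $\alpha$ acts on them. By Corollary~\ref{cor:invariant}, there are classes $\eta'_S\in H(U'_0/h)$ with $\alpha\pi\eta_S=\pi\eta_S'$. Applying Theorem~\ref{thm:cob}(\ref{c4}) to $w_n$ and to the $\iota_S$ gives
\[
\pi\tilde w\alpha\xi=\pm\alpha w_n\xi=\sum_S\pm\iota_S\alpha\pi\eta_S=\pi\sum_S\pm\iota_S\eta_S' .
\]
By~\eqref{eq:inj}, $\tilde w\alpha\xi=\sum_S\pm\iota_S\eta'_S$. Using~\eqref{eq:kappa} again, and applying Theorem~\ref{thm:cob}(\ref{c4}) to $G$, we conclude that
\[
F\alpha\xi=\pm G\pi\eta'_{S_*}=\pm G\alpha\pi\eta_{S_*}=\pm\alpha F\xi .\qedhere
\]
\end{proof}

\subsection{The genus bounds}

\begin{proof}[Proof of Theorem~\ref{thm:map}]
Lemma~\ref{lem:Lee} and Proposition~\ref{prop:commute} show that $F$ has the required properties. The inequalities now follow as in \cite[Theorem 1]{LS}. The map $F$ takes the classes in Definition~\ref{def:inv} for $(K_0,q)$ to such classes for $(K_1,q-2g)$, and it is an isomorphism on $\F^2$. So
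\[
r^\alpha_+(K_1)\ge r^\alpha_+(K_0)-2g,\qquad s^\alpha_+(K_1)\ge s^\alpha_+(K_0)-2g .
\]
A double has an orientation-reversing diffeomorphism. So the reversed cobordism and the mirror cobordism also satisfy the hypotheses. Applying these inequalities to them gives the remaining bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Let $X=W\cup B^4$. Turning the handle decomposition upside down if necessary, we may assume that $X$ has no $3$-handles. Then $X=Z\cup B^4$ for a contractible $2$-handlebody $Z$, and $DZ=X\#-X$.

Form this connected sum away from the surface, and remove a small ball centered on the surface. We obtain a genus $g$ cobordism in $DZ^{\circ\circ}$ from the unknot to $K$. It is null-homologous because $H_2(DZ)=0$. The four invariants vanish on the unknot \cite[Lemma 4.1]{LS}, so Theorem~\ref{thm:map} gives the bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
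In cases (1) and (2), $S^3_0(K)$ bounds a $2$-handlebody $E$ with $\chi(E)=0$. In case (1) it is the exterior of a ribbon disk, and in case (2) it is the mapping torus of the handlebody. Attach a $2$-handle to $E$ along a meridian of $K$ so as to undo the surgery. The result is a $2$-handlebody $W$ with boundary $S^3$, and the cocore of the new handle is a disk bounded by $K$ or its mirror.

The map $\pi_1(\partial E)\to\pi_1(E)$ is onto, and the meridian normally generates $\pi_1(\partial E)$. So $W$ is simply connected. Since $\chi(W)=1$, it is contractible, and Theorem~\ref{thm:ball} applies.

In case (3), close up the trace of the surgery with $n$ $3$-handles and a $4$-handle. This gives a homotopy sphere without $1$-handles. The complement of its $0$-handle, turned upside down, is a homotopy ball without $3$-handles. In it, the core of a $2$-handle is a slice disk for the mirror of $K$.
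\end{proof}

\section{Further remarks}\label{sec:further}

The map $F$ does not depend on $\alpha$. So over $\F_2$, Theorem~\ref{thm:map} applies equally to the invariants built from several operations at once in \cite[Section 6]{LS}.

The hypothesis on $H_2(Z;\F)$ cannot be dropped. For $Z=\natural^n(S^2\times D^2)$ the double is $\#^n(S^2\times S^2)$, and every knot of Arf invariant zero bounds a null-homologous disk in such a manifold~\cite{Rob}. This is also where our argument stops. If a homotopy ball has $3$-handles, then its $2$-skeleton has nonzero second homology, and Step~1 of Proposition~\ref{prop:vanish} breaks down.

\begin{question}
Do $r^\alpha_\pm$ and $s^\alpha_\pm$ bound the genus in all homotopy $4$-balls? In particular, do they vanish on a knot that shares its $0$-surgery with a slice knot that is not assumed to be ribbon?
\end{question}

The rank condition depends on the characteristic of $\F$, which suggests a second question.

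\begin{question}
Suppose that $H_2(Z;\mathbb Q)=0$ but $H_2(Z;\F_p)\ne0$. Can a knot with $s^{\F_p}\neq0$, or with a nonzero refined invariant at $p$, be slice in $DZ$?
\end{question}

Finally, Proposition~\ref{prop:commute} is proved on homology, and says nothing about higher-order operations.

\begin{question}
When $\F=\F_p$, is the map on Khovanov homology in Theorem~\ref{thm:map} induced by a map of $p$-local Khovanov spectra?
\end{question}

\end{document}
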